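\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Algebraic decay of correlations in $O(N)$-symmetric models\\
at and below the marginal exponent $\alpha=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two-dimensional $O(N)$-symmetric spin systems with a bounded measurable
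interaction and couplings of order at most $\|x\|^{-\alpha}$. At every temperature
there is an $\epsilon>0$ such that, for $\alpha\ge4-\epsilon$, spin-spin correlations
decay at least algebraically under all Gibbs measures. This was known for $\alpha>4$
and continuous interactions. For smooth interactions one can take
$\epsilon=e^{-C\beta}$, which is optimal up to the value of $C$. In particular, the
$XY$ model has no phase with logarithmic decay at $\alpha=4$, and it keeps a
Kosterlitz--Thouless phase for $\alpha$ slightly below $4$.

Algebraic decay also holds for all recurrent couplings with a regular tail. For
arbitrary couplings we obtain a bound that is exponential in the effective resistance,
and we show that recurrence alone implies no rate of decay.
\end{abstract}

\noindent\textbf{Keywords:} long-range spin systems -- continuous symmetry -- decay of
correlations -- Mermin--Wagner theorem -- Kosterlitz--Thouless phase

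\tableofcontents

\section{Introduction and results}

\subsection{The model and earlier results}

Fix $N\ge2$. A configuration assigns a unit vector $S_u\in\mathbb S^{N-1}$ to every
$u\in\Z^2$. Its energy in a finite set $\Lambda$ is
\begin{equation}\label{eq:H}
H_\Lambda(S)=-\sum_{\{u,v\}\cap\Lambda\ne\emptyset}J_{uv}\,V(S_u\cdot S_v).
\end{equation}
The couplings form a real symmetric matrix with zero diagonal, normalized so that
$\sum_v|J_{uv}|\le1$ for all $u$. We write $J_{u-v}$ when they are translation
invariant. The Gibbs measure $\av{\cdot}_\Lambda^{J,\bar S}$ has density proportional
to $e^{-\beta H_\Lambda}$ with respect to the uniform probability on
$(\mathbb S^{N-1})^\Lambda$, the other spins being frozen to $\bar S$. Infinite-volume
Gibbs measures $\mu$ are defined by the DLR equations. The $XY$ model is the case
$N=2$, $V(t)=t$. The sup-norm on $\Z^2$ is denoted by $\|\cdot\|$.

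\medskip
The absence of symmetry breaking in such systems goes back to Mermin and
Wagner~\cite{MW,Mermin}; see also~\cite{DS,Pfister,BPK}. Ioffe, Shlosman and
Velenik~\cite{ISV} proved it for every continuous $V$, provided that the random walk
with steps proportional to $|J_x|$ is recurrent. For $J_x\asymp\|x\|^{-\alpha}$ this
means $\alpha\ge4$. For $\alpha<4$ the $XY$ model orders at low
temperature~\cite{KP,FILS}.

Algebraic upper bounds on $\av{S_0\cdot S_x}$ were first obtained by McBryan and
Spencer~\cite{MS} for nearest-neighbor models. They were extended to smooth
short-range interactions in~\cite{Shlosman}, to continuous finite-range ones
in~\cite{ISV}, and to $V(t)=t$ with $\alpha>4$ by Messager, Miracle-Sol\'e and
Ruiz~\cite{MMR}. The closest result to ours is that of Gagnebin and
Velenik~\cite{GV}, which covers every continuous $V$ and every $\alpha>4$. A result of
Gagnebin, Mi\l o\'s and Peled on measurable nearest-neighbor potentials is announced
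in~\cite[Section~2.6]{PS}. Proofs of exponential decay for the nearest-neighbor model
with $V(t)=t$ and $N\ge3$ have recently appeared~\cite{OpenAI,DHY}.

At $\alpha=4$, the bounds we are aware of decay more slowly than any
power~\cite{MMR}, and the spin-wave approximation predicts a negative power of
$\log\|x\|$. Gagnebin and Velenik ask what happens in the rest of the recurrent regime,
and doubt on these grounds that algebraic decay persists. The question is also disputed
in the physics literature. Following Sak's criterion~\cite{Sak}, Giachetti, Defenu,
Ruffo and Trombettoni~\cite{GDRT} (see also~\cite{Giachetti}) predict that the $XY$
model has an intermediate Kosterlitz--Thouless phase for $15/4<\alpha<4$. Pan, Fan and
Deng~\cite{PFD} argue, with support from simulations, that there is no such phase for
any $\alpha\le4$, and that the low-temperature decay at $\alpha=4$ is logarithmic.

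\subsection{Assumptions and results}

Given $\Phi:(0,\infty)\to[1,\infty)$ and $\epsilon\in[0,1]$, let $\cJ(\Phi,\epsilon)$
be the set of couplings such that
\begin{equation}\label{eq:tail}
\sum_{v:\,\|v-u\|>r}|J_{uv}|\le\tau(r):=\Phi(r)\,r^{\epsilon-2}
\qquad\text{for all }u\in\Z^2,\ r>0 .
\end{equation}
The condition is void for $r\le1$. Couplings of order at most
$\|u-v\|^{-(4-\epsilon)}$ satisfy it with a constant $\Phi$. We make two assumptions.
\begin{itemize}
\item[\textbf{A1.}] $\Phi$ is nondecreasing, $\Phi(r^2)\le Q\,\Phi(r)$ for some $Q\ge1$
and all $r\ge1$, and
\[
\int_2^\infty\frac{\dd r}{r\,\Phi(r)\log r}=\infty .
\]
\item[\textbf{A2.}] $V:[-1,1]\to\R$ is bounded and Borel measurable.
\end{itemize}

\begin{theorem}\label{thm:main}
Assume A1 and A2, and let $\beta>0$. There exist $\epsilon,\eta,C>0$, depending only on
$N$, $\beta V$ and $\Phi$, such that for every $J\in\cJ(\Phi,\epsilon)$ and every
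infinite-volume Gibbs measure $\mu$ of~\eqref{eq:H},
\[
|\av{S_0\cdot S_x}_\mu|\le C\|x\|^{-\eta}\qquad\text{for all }x\ne0 .
\]
In particular, algebraic decay holds at all temperatures when $J\in\cJ(\Phi,0)$, for
instance when $\alpha=4$.
\end{theorem}

\begin{remark}
Let $J_x\asymp\Phi(\|x\|)\|x\|^{-4}$, where $\Phi$ has the first two properties in A1.
Then $\psi(k):=\sum_xJ_x(1-\cos k\cdot x)\asymp|k|^2\Phi(1/|k|)\log(1/|k|)$ near $0$,
so the integral condition in A1 is exactly the recurrence of the walk. It holds for
$\Phi(r)\asymp\log\log r$, whereas the $XY$ model orders at low temperature for
$\Phi(r)\asymp(\log\log r)^{1+\kappa}$, $\kappa>0$; see~\cite{FILS,ISV}. The
boundedness in A2 cannot simply be dropped, since hard-core interactions can break the
symmetry~\cite{ISV}.
\end{remark}

For smooth interactions, the dependence on $\beta$ can be made explicit.

\begin{theorem}\label{thm:smooth}
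Let $V\in C^2([-1,1])$ and let $\Phi$ be constant. There is $C=C(N,V,\Phi)$ with the
following property. If $\beta\ge1$, $\eta=e^{-C\beta}$ and $J\in\cJ(\Phi,\eta)$, then
every Gibbs measure satisfies $|\av{S_0\cdot S_x}_\mu|\le4\|x\|^{-\eta}$ for all
$x\ne0$.
\end{theorem}

Both occurrences of $e^{-C\beta}$ are optimal up to the value of $C$, as the next
statement shows. A \emph{periodic state} is a limit of Gibbs measures on even tori with
periodized couplings.

\begin{corollary}\label{cor:XY}
Consider the $XY$ model with $J_x\propto\|x\|_1^{-\alpha}$, $\sum_xJ_x=1$ and
$3\le\alpha\le4$. Put $\ell=\log\frac2{4-\alpha}\in(0,\infty]$. There are absolute
constants $\beta_0,c,C>0$ such that, for $\beta\ge\beta_0$, every periodic state has the
following properties.
\begin{enumerate}
\item[(i)] If $\beta\le c\ell$, then
$c\|x\|^{-1}\le\av{S_0\cdot S_x}\le4\|x\|^{-\exp(-C\beta)}$ for all $x\neq0$.
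\item[(ii)] If $\beta\ge C\ell$, then $\lim_{x\to\infty}\av{S_0\cdot S_x}\ge1/2$.
\item[(iii)] If $\alpha=4$, then $\av{S_0\cdot S_x}\ge1/2$ for
$\|x\|\le\exp(e^{c\beta})$.
\end{enumerate}
\end{corollary}

Thus long-range order sets in at $\beta\asymp\log\frac1{4-\alpha}$ as
$\alpha\uparrow4$. The intermediate phase predicted in~\cite{GDRT} exists for $\alpha$
close to $4$, and the logarithmic law of~\cite{PFD} cannot hold asymptotically. By
(iii), at low temperature the decay only becomes visible at doubly exponential
distances.

\medskip
Theorems~\ref{thm:main} and~\ref{thm:smooth} are proved in Section~\ref{sec:main}. In
Mermin's inequality~\cite{Mermin}, a long edge contributes to the cost of a spin wave
only to the extent that its endpoints are correlated. Any decay estimate therefore
lowers this cost, and so improves itself. This is a rigorous counterpart of the
renormalization of the long-range coupling in~\cite{Sak,GDRT}.

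To handle measurable $V$, we rotate each spin by a small random angle. Given the result,
the original system is weakly coupled, a mechanism familiar from the study of
time-evolved Gibbs measures~\cite{vER}. We control it by cluster
swapping~\cite{vdB,Sheffield}, in the Edwards--Sokal form~\cite{ES}. The idea of
confining the roughness of $V$ to a subcritical percolation comes from~\cite{ISV,GV}.

\subsection{Results for arbitrary couplings}

Let $\bar J$ be a symmetric probability on $\Z^2$ whose support generates $\Z^2$, and
let $\psi(k)=\sum_y\bar J_y(1-\cos k\cdot y)$. The effective resistance of the network
with conductances $\bar J_{u-v}$ is
\[
\cR(0,x)=2\int_{[-\pi,\pi]^2}\frac{1-\cos k\cdot x}{\psi(k)}\,\frac{\dd k}{(2\pi)^2}.
\]

\begin{theorem}\label{thm:resist}
Assume A2 and $|J_{uv}|\le\bar J_{u-v}$. There exist $c,C>0$, depending only on $N$,
$\beta V$ and $\bar J$, such that every Gibbs measure satisfies
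\[
|\av{S_0\cdot S_x}_\mu|\le Ce^{-c\,\cR(0,x)}\qquad\text{for all }x .
\]
If $\bar J$ is recurrent, then every Gibbs measure is $SO(N)$-invariant.
\end{theorem}

Some regularity of the tail is needed in Theorem~\ref{thm:main}, because recurrence
alone gives no rate in terms of the distance.

\begin{theorem}\label{thm:slow}
Let $2<\alpha<4$, let $\beta$ be large enough (depending on $\alpha$), and let
$a:\Z^2\to(0,\infty)$ tend to $0$ at infinity. There are recurrent couplings
$0\le J_x\le\|x\|^{-\alpha}$ such that every translation-invariant Gibbs measure of the
$XY$ model satisfies $\av{S_0\cdot S_x}_\mu>a(x)$ for infinitely many $x$.
\end{theorem}

\subsection{Open problems}
\begin{itemize}
\item We obtain the intermediate phase only for $\alpha$ close to $4$. The threshold
$15/4$ predicted in~\cite{GDRT} is beyond our method.
\item Corollary~\ref{cor:XY}(iii) shows that $e^{-C\beta}$ is the right exponent for a
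bound with a fixed prefactor. We do not prove that the asymptotic exponent of the $XY$
model at $\alpha=4$ is exponentially small in $\beta$.
\item When $V$ is not smooth, we do not know the best dependence of $\eta$ and
$\epsilon$ on $\beta$.
\end{itemize}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:smooth}}\label{sec:main}

In this section $0\le\epsilon\le\frac1{10}$ and $\cJ=\cJ(\Phi,\epsilon)$. This class is
stable under translations and under decreasing the $|J_{uv}|$. Put $f=\beta V$. After
subtracting a constant from $V$, we may assume that $\int f(S\cdot S')\,\dd S=0$. Let
$b=\sup|f|$, $B(u,r)=\{v:\|v-u\|\le r\}$ and $B_r=B(0,r)$.

We write $X\lesssim Y$ for $X\le CY$. Constants may depend on $N,V,\Phi$ and, from
Section~\ref{ssec:general} on, also on $\beta$. They never depend on $\epsilon$, $J$,
the volume or the boundary condition. By A1, $\Phi$ grows at most like a power of the
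logarithm, and $\Phi(tr)\lesssim t^{1/10}\Phi(r)$ for $r,t\ge1$. Hence
\begin{equation}\label{eq:tau}
\tau(r/t)\le t^2\tau(r),\qquad \tau(tr)\lesssim t^{-7/4}\tau(r),\qquad
\tau(r)\lesssim r^{-7/4}\qquad(r,t\ge1).
\end{equation}

Call a function $F$ \emph{balanced} if $\int_{SO(N)}F(gS)\,\dd g=0$ for every $S$,
where $g$ acts on all the spins at once. For finite sets $A\subset\Lambda$, let
\[
m(A,\Lambda)=\sup\bigl|\av{F}_\Lambda^{J,\bar S}\bigr| ,
\]
where the supremum is over $J\in\cJ$, all $\bar S$, and all balanced $F$ with
$|F|\le1$ that depend only on the spins in $A$. This quantity is nondecreasing in $A$
and, by consistency, nonincreasing in $\Lambda$. We abbreviate $m(r,R)=m(B_r,B_R)$ and
$m(R)=m(0,R)$. Conditioning on the spins outside $\Lambda$ gives
\begin{equation}\label{eq:DLR}
|\av{S_0\cdot S_x}_\mu|\le m(\{0\},\Lambda)\qquad\text{if }0\in\Lambda,\ x\notin\Lambda .
\end{equation}
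It is therefore enough to bound $m(R)$ by a negative power of $R$.

\subsection{Tools for the induction on scales}

\subsubsection{Deleting edges and chaining annuli}

To \emph{delete} an edge means to set its coupling to zero. The following lemma is
proved in Appendix~\ref{app:tech}.

\begin{lemma}\label{lem:delete}
Let $J'$ be obtained from $J\in\cJ$ by deleting a set $D$ of edges that meet
$\Lambda$. For $|F|\le1$, the difference
$|\av F_\Lambda^{J,\bar S}-\av F_\Lambda^{J',\bar S}|$ is
\begin{enumerate}
\item[(i)] at most $2b\sum_{e\in D}|J_e|$;
\item[(ii)] at most $CbR^2\tau(\rho)\,\omega(R)$, where
$\omega(R)=(m(\sqrt R)+R^{-1/2})^{1/2}$, if $\Lambda=B_R$, $R\ge1$, and all edges of
$D$ are longer than some $\rho\ge\sqrt R$.
\end{enumerate}
\end{lemma}

A superscript $\circ$ will mark quantities defined with the class $\cJ(2\Phi,0)$. For
$\epsilon>0$ put $\bar R=2^{1/(4\epsilon)}$. Deleting the edges longer than $\bar R^4$
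maps $\cJ$ into $\cJ(2\Phi,0)$, so (i) and~\eqref{eq:tau} give
\begin{equation}\label{eq:trunc}
\tau(R)\le\tau^\circ(R),\qquad m(r,R)\le m^\circ(r,R)+Cb/\bar R\qquad(1\le R\le\bar R).
\end{equation}
For finite sets $A\subset A'$, let $d(A,A')$ be the supremum of the difference in
Lemma~\ref{lem:delete} when $\Lambda=A$ and $D$ consists of edges between $A$ and the
complement of $A'$.

\begin{lemma}\label{lem:chain}
Let $A_0\subset\dots\subset A_n$ be finite sets and $0<\delta\le\frac14$. Suppose that
$m(A_k,A_{k+1})\le\delta^2$ and $d(A_k,A_{k+i})\le\delta^{3i}$ whenever
$0\le k<k+i\le n$. Then $m(A_0,A_n)\le(2\delta)^n$.
\end{lemma}

\begin{proof}
We use induction on $n$, the cases $n\le1$ being clear. Let $F$ and $J$ be as in the
definition of $m(A_0,A_n)$. For $2\le i\le n$, let $J^i$ be $J$ with the edges between
$A_1$ and $A_i^c$ deleted, and let $J^{n+1}=J$. Put $F_i(S)=\av F_{A_1}^{J^i,S}$. Since
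$F_i(gS)=\av{F\circ g}_{A_1}^{J^i,S}$, each $F_i$ is balanced. For $i\le n$ it depends
only on the spins in $A_i$. Moreover $|F_2|\le\delta^2$, and for $i\ge3$,
\[
|F_i-F_{i-1}|\le d(A_1,A_{i-1})\le\delta^{3(i-2)}\le\delta^i .
\]
By consistency,
$\av F_{A_n}=\av{F_2}_{A_n}+\sum_{i=3}^{n+1}\av{F_i-F_{i-1}}_{A_n}$. We apply the
induction hypothesis to $A_i\subset\dots\subset A_n$ for $i\le n$, and the trivial
bound for $i=n+1$. This yields
$|\av F_{A_n}|\le\sum_{i=2}^{n+1}\delta^i(2\delta)^{n-i}\le(2\delta)^n$.
\end{proof}

\subsubsection{Mermin's inequality}

Let $g_t$ be the rotation by the angle $t$ in a fixed two-dimensional subspace of
$\R^N$. Every element of $SO(N)$ is a product of at most $N/2$ such rotations, in
various planes and with $|t|\le\pi$. For balanced $F$ we have
$\av F=\int(\av F-\av{F\circ g})\,\dd g$. So, to bound $m(A,\Lambda)$ up to a factor
$N/2$, it suffices to bound $|\av{F\circ g_t}_\Lambda-\av F_\Lambda|$ for all planes,
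all $|t|\le\pi$ and all $|F|\le1$ depending on the spins in $A$. Note also that a
function with zero mean along every orbit of $(g_t)$ is balanced.

For $h\in\R^\Lambda$ write $g_hy=(g_{h_u}y_u)_{u\in\Lambda}$, and let $\partial_u$ be
the derivative in $h_u$ at $h=0$. Let $p$ be a probability density on
$(\mathbb S^{N-1})^\Lambda$, bounded away from $0$, such that $h\mapsto p(g_hy)$ is
$C^2$ with uniformly bounded derivatives. Since $\int\partial_u\partial_vp=0$, we have
\begin{equation}\label{eq:Gamma}
\Gamma_{uv}:=\int(\partial_u\log p)(\partial_v\log p)\,p
=-\int(\partial_u\partial_v\log p)\,p .
\end{equation}
We differentiate $\int F(g_{th}y)p(y)\,\dd y=\int F(y)p(g_{-th}y)\,\dd y$ in $t$ and use
the Cauchy--Schwarz inequality. For $|F|\le1$ and $|t|\le\pi$, this gives
\begin{equation}\label{eq:Mermin}
\Bigl|\int (F\circ g_{th})\,p-\int F\,p\Bigr|^2\le\pi^2\sum_{u,v\in\Lambda}\Gamma_{uv}h_uh_v .
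\end{equation}

\subsubsection{Choice of the spin wave}

Let $q:[1,\infty)\to[0,1]$ be nonincreasing. It will be the factor by which edges of a
given length are weakened. Define
\[
K(R)=1+\int_1^R\rho\,\tau(\rho)\,q(\rho)\,\dd\rho,\qquad
Z(r,R)=\int_r^R\frac{\dd t}{t\,K(t^2\wedge R)} .
\]
Here $K$ plays the role of the stiffness at scale $R$, and $Z$ that of the resistance
of an annulus. The next lemma is also proved in Appendix~\ref{app:tech}.

\begin{lemma}\label{lem:wave}
Let $1\le r<R$ and $Z(r,R)\ge1$. Let $\gamma_{uv}=\gamma_{vu}\ge0$ satisfy
\[
\sum_v\gamma_{uv}\le1,\qquad\sum_{v:\,\|v-u\|>2\rho}\gamma_{uv}\le\tau(\rho)q(\rho)
\qquad(u\in B_R,\ 1\le\rho\le R).
\]
Then there is $h:\Z^2\to[0,1]$, equal to $1$ on $B_r$ and to $0$ outside $B_R$, with
$\sum_{u,v}\gamma_{uv}(h_u-h_v)^2\lesssim1/Z(r,R)+1/r$.
\end{lemma}

When $\epsilon=0$, we work with the scales $R_n=\exp(2^n)$ and put
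$k_n=2^{-n}K(R_n)$. In this case
\begin{equation}\label{eq:Ksum}
K(R_n)\le1+\Phi(R_0)+Q\sum_{i<n}2^i\,\Phi(R_i)\,q(R_i).
\end{equation}
A1 implies $\sum_n1/\Phi(R_n)=\infty$. As $k_n\le2\Phi(R_n)$, also
$\sum_n1/k_n=\infty$. Given $M\ge1$, we can thus cut the scales into \emph{blocks}
$[n_l,n_{l+1})$ as follows: $n_0=\lceil M\rceil$, and $n_{l+1}$ is the least integer
such that
\[
n_{l+1}\ge n_l+3\qquad\text{and}\qquad\sum_{n_l\le n<n_{l+1}}1/k_n\ge M .
\]
Let $l(n)$ be the index of the block containing $n$, with $l(n)=0$ for $n<n_0$.

\begin{lemma}\label{lem:blocks}
Let $\epsilon=0$ and $0<\delta\le\frac14$. Suppose that, for some $b'\ge\max(1,b)$,
\begin{equation}\label{eq:blockhyp}
m(R_n,R_{n'})^2\le b'\Bigl(\frac1{Z(R_{n+1},R_{n'-1})}+\frac1{R_n}\Bigr)
\qquad\text{whenever }n'\ge n+3 .
\end{equation}
Take $M=Cb'\delta^{-4}$, with $C=C(\Phi)$ large. Then
$m(R_{n_i},R_{n_l})\le(2\delta)^{l-i}$ for all $i\le l$.
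\end{lemma}

\begin{proof}
The substitution $\rho\to\rho^2$ shows that $K(R^2)\le2QK(R)$. Hence
$\frac12\le k_{n+1}/k_n\le Q$, and
\[
Z(R_{n+1},R_{n'-1})\ge\sum_{j=n+1}^{n'-2}\frac{2^j}{K(R_{j+2})}
\gtrsim\sum_{j=n}^{n'-1}\frac1{k_j}.
\]
Put $A_l=B_{R_{n_l}}$. Since $R_{n_0}\ge M$, we get $m(A_l,A_{l+1})^2\lesssim b'/M$. By
Lemma~\ref{lem:delete}(i) and~\eqref{eq:tau}, for $j\ge1$,
\[
d(A_l,A_{l+j})\lesssim bR_{n_l}^2\,\tau(R_{n_{l+j}}/2)\lesssim b/R_{n_{l+j}}\le b'M^{-j}.
\]
So Lemma~\ref{lem:chain} applies.
\end{proof}

\subsection{Warm-up: smooth interactions}\label{ssec:smooth}

We prove Theorem~\ref{thm:smooth}. Take for $p$ the Gibbs density in $\Lambda=B_{2R}$,
and let $h$ vanish outside $\Lambda$. By~\eqref{eq:Gamma},
\[
\sum_{u,v}\Gamma_{uv}h_uh_v=-\sum_{\{u,v\}}J_{uv}\,\av{f_2(S_u,S_v)}_\Lambda\,(h_u-h_v)^2,
\qquad f_2(S,S')=\frac{\dd^2}{\dd t^2}f(g_tS\cdot S')\Big|_{t=0}.
\]
The function $f_2$ is symmetric, bounded by $C\beta$, and balanced in its first
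argument. If $u\in B_R$, $\rho\le R$ and $\|v-u\|>2\rho$, conditioning on the spins
outside $B(u,\rho)$ gives $|\av{f_2(S_u,S_v)}_\Lambda|\le C\beta\,m(\rho)$. We can thus
apply Lemma~\ref{lem:wave} with $q(\rho)=m(\rho)$ and
$\gamma_{uv}=|J_{uv}\av{f_2(S_u,S_v)}_\Lambda|/(C\beta)$. Together
with~\eqref{eq:Mermin}, it gives
\begin{equation}\label{eq:smooth}
m(r,2R)^2\lesssim\beta\Bigl(\frac1{Z(r,R)}+\frac1r\Bigr)\qquad(1\le r<R).
\end{equation}
(This is trivial if $Z(r,R)<1$.) Observe that $Z$ is itself defined in terms of $m$.

\paragraph{Step 1: if $\epsilon=0$, then $K(\infty)\le e^{C\beta}$.}
By~\eqref{eq:smooth}, Lemma~\ref{lem:blocks} applies with $b'=C\beta$ and
$\delta=\frac1{32}$. Thus $M\lesssim\beta$ and $q(R_n)\le16^{-l(n)}$. Blocks have length
at least $3$, so $l(n)-l(i)\le1+(n-i)/3$ for $i\le n$. Then~\eqref{eq:Ksum} gives
\[
k_n\lesssim\sum_{i\le n}2^{i-n}4^{-l(i)}\lesssim4^{-l(n)} .
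\]
By the minimality of $n_{l+1}$, it follows that $n_{l+1}-n_l\le3+CM4^{-l}$. Summing,
$n_l\le3l+C\beta$, so that $l(n)\ge n/3-C\beta$. Using~\eqref{eq:Ksum} once more,
$K(\infty)\lesssim\sum_n2^n16^{-l(n)}\le e^{C\beta}$.

\paragraph{Step 2: algebraic decay.}
Let $K_1=K^\circ(\infty)+2$. By Step~1 for $2\Phi$, we have $K_1\le e^{C\beta}$. With a
large constant $C_1$, set
\[
L=\exp(C_1\beta K_1),\qquad\eta=\log2/\log L,\qquad\epsilon=\eta^3 .
\]
We claim that $m(L^n)\le2^{1-n}$ for all $n\ge0$. This is trivial for $n\le1$. Assume
it for all indices smaller than $n$. Then $m(\rho)\le4\rho^{-\eta}$ for
$1\le\rho\le L^n$. We use~\eqref{eq:trunc} for $\rho\le\bar R$, and this bound for
$\rho>\bar R$, to get
\[
K(L^n)\le K^\circ(\infty)+C\beta\,\frac{\log\bar R}{\bar R}
+\frac{8\Phi}{\eta}\,\bar R^{-\eta/2}\le K_1 .
\]
The last inequality holds for large $C_1$, because then $\eta$ is small,
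$\beta\le1/\eta$ and $\bar R=2^{1/(4\eta^3)}$. Now let $R=L^k$ with $1\le k<n$.
By~\eqref{eq:smooth},
\[
m(R,LR)^2\lesssim\beta K_1/\log L=1/C_1 .
\]
By Lemma~\ref{lem:delete}(ii) and the bound $\omega(R)\le3R^{-\eta/4}$,
\[
d(B_R,B_{L^iR})\lesssim\beta R^2\tau(L^iR/2)\,\omega(R)\lesssim\beta L^{-i}.
\]
For large $C_1$, Lemma~\ref{lem:chain} therefore applies to
$B_L\subset\dots\subset B_{L^n}$ with $\delta=\frac14$, and proves the claim.

Hence $m(\rho)\le4\rho^{-\eta}$ for all $\rho>0$. Since
$\eta\ge\epsilon\ge e^{-C\beta}$, Theorem~\ref{thm:smooth} follows
from~\eqref{eq:DLR} on letting $\rho\uparrow\|x\|$.\qed

\subsection{Measurable interactions}\label{ssec:general}

We now assume only A2, and look for a substitute for~\eqref{eq:smooth}. Fix $\Lambda$,
$J$, $\bar S$ and a plane of rotation. Let $|J|$ be the matrix $(|J_{uv}|)$, and put
\[
G=\sum_{n\ge1}n2^{-n}|J|^n,\qquad G(A,A')=\sum_{u\in A,\,v\in A'}G_{uv}.
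\]
We define $|J|(A,A')$ in the same way. The rows of $G$ sum to at most $2$. The tail
bound~\eqref{eq:tail} is not used in this subsection.

\subsubsection{Smoothing the measure}

Let $\varphi$ be the probability density on $\R$ proportional to
$\cos^4(\frac{\pi t}{2\sigma})\one_{|t|\le\sigma}$. The width $\sigma$ is fixed in
Lemma~\ref{lem:perco} below. The density $\varphi$ is $C^2$, and $s=\varphi'/\varphi$
satisfies $\int(s^2+|s'|)\varphi<\infty$.

Let $S$ have the Gibbs density $p_0$ in $\Lambda$. Let $(\xi_u)_{u\in\Lambda}$ be
i.i.d.\ with density $\varphi$, independent of $S$, and put $Y=g_\xi S$. The density
$p$ of $Y$ satisfies
\[
p(g_hy)=\int p_0(g_{-\xi}y)\prod_u\varphi(\xi_u+h_u)\,\dd\xi ,
\]
so~\eqref{eq:Gamma} and~\eqref{eq:Mermin} apply to it. From now on $\Gamma$ refers to
this $p$. The law of $\xi$ given $Y=y$ is
$\nu_y(\dd\xi)=p(y)^{-1}p_0(g_{-\xi}y)\prod_u\varphi(\xi_u)\,\dd\xi$. Differentiating,
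\begin{equation}\label{eq:Hess}
\partial_u\partial_v\log p(y)=\iint X_{uv}(\xi^1,\xi^2)\,\nu_y(\dd\xi^1)\,\nu_y(\dd\xi^2),
\end{equation}
where
\[
X_{uv}=\tfrac12\Delta_u\Delta_v+\one_{u=v}\,s'(\xi^1_u),\qquad
\Delta_u=s(\xi_u^1)-s(\xi_u^2).
\]
For a set $D$ of edges meeting $\Lambda$, let $p_0^D$, $p^D$ and $\nu_y^D$ be the same
objects after deleting $D$. Changing one spin changes $p_0^D$ by a factor at most
$e^{2b}$. Hence the one-site marginals of $\nu^D_y$ are at most $e^{2b}\varphi$, and
\begin{equation}\label{eq:moment}
\int\bigl(s(\xi_u)^2+|s'(\xi_u)|\bigr)\,\nu_y^D(\dd\xi)\lesssim1
\qquad\text{uniformly in }u,y,D .
\end{equation}

\subsubsection{Cluster decomposition}

Sample $Y$ from $p$. Given $Y$, sample independent \emph{replicas}: $\xi^1,\xi^2$ from
$\nu_Y$, and $\xi^3,\xi^4$ from $\nu_Y^D$. Let $S^i=g_{-\xi^i}Y$ in $\Lambda$ and
$S^i=\bar S$ outside. For an edge $e=\{u,v\}$ meeting $\Lambda$, put
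\[
w_e=\exp\Bigl(J_e\sum_if(S^i_u\cdot S^i_v)\Bigr),
\]
where $i$ runs over $\{1,2\}$ if $e\in D$, and over all replicas otherwise. Let
$\underline w_e$ be the smallest value of $w_e$ obtainable by permuting the replicas,
separately at each site, and let $\lambda_e=\log(w_e/\underline w_e)$. Then
$0\le\lambda_e\le8b|J_e|$. Given $Y$ and the replicas, we declare each edge \emph{open},
independently, with probability $1-e^{-\lambda_e}$.

\emph{Clusters} are the components of $\Lambda$ for the open edges with both endpoints
in $\Lambda$. We write $u\lr v$ if $u$ and $v$ lie in the same cluster. A cluster, and
each of its sites, is \emph{marked} if the cluster contains an endpoint of an open edge
of $D$.

Given $Y$ and the set $O$ of open edges, which is almost surely finite, the replicas
have density proportional to
\[
\prod_{u,i}\varphi(\xi^i_u)\prod_{e\notin O}\underline w_e\prod_{e\in O}(w_e-\underline w_e).
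\]
This expression has the following \emph{swap symmetry}. It is unchanged when one
permutation of the replicas is applied at all sites of a cluster, provided that the
cluster is unmarked or that the permutation preserves $\{1,2\}$.

We shall also use the \emph{two-replica version} of this construction, in which
$D=\emptyset$ and only $\xi^1,\xi^2$ are present. In both versions, $\P_\xi$ denotes
the conditional probability given all the replicas, but not $Y$. The following
estimates are proved in Appendix~\ref{app:perco}.

\begin{lemma}\label{lem:perco}
If $\sigma=\sigma(N,f)$ is small enough, the following holds.
\begin{enumerate}
\item[(a)] Let $T$ be a tree in $\Lambda$ with no edge in $D$, and let $T'$ be a finite
set of other edges. Then
$\P_\xi(T\cup T'\subset O)\le\prod_{e\in T}\frac12|J_e|\prod_{e\in T'}8b|J_e|$.
\item[(b)] Let $u\in A'\subset\Lambda$. If $D$ contains all edges leaving $A'$ and no
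edge inside $A'$, then $\P_\xi(u\text{ marked})\lesssim G(u,A'^c)$.
\item[(c)] If $D$ is the set of edges leaving $\Lambda$, then
$\sum_v\sup_\xi\P_\xi(u\lr v,\ u\text{ marked})\lesssim G(u,\Lambda^c)$.
\end{enumerate}
\end{lemma}

These bounds are uniform in the replicas. By~\eqref{eq:moment}, they therefore also
hold, up to a constant, for expectations weighted by $|X_{uv}|$ or
$|\Delta_u\Delta_v|$, evaluated on either pair of replicas. We use this without further
comment.

\begin{lemma}\label{lem:local}
Let $A_i\subset A_i'\subset\Lambda$ for $i=1,2$, with $A_1'\cap A_2'=\emptyset$, and let
$D$ be the set of edges leaving $A_1'$ or $A_2'$. Let $U(y,\xi^1,\xi^2)$ depend only on
the sites in $A_1\cup A_2$, and suppose that $|U|\le1$ or $|U|\le|\Delta_u\Delta_v|$.
Put $\tilde U(y)=\iint U\,\dd\nu^D_y\,\dd\nu^D_y$. Then
\[
|\E\,U(Y,\xi^1,\xi^2)-\E\,\tilde U(Y)|\lesssim G(A_1,A_1'^c)+G(A_2,A_2'^c).
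\]
\end{lemma}

\begin{proof}
We have $\E\,\tilde U(Y)=\E\,U(Y,\xi^3,\xi^4)$. On the event that no site of
$A_1\cup A_2$ is marked, the two expectations agree: apply the permutation $(13)(24)$
to all clusters meeting this set. On the complementary event, use
Lemma~\ref{lem:perco}(b).
\end{proof}

For this choice of $D$, the restriction of $\xi$ to $A_i'$ is independent of the rest
under $\nu_y^D$. Its law depends only on the restriction of $y$ to $A_i'$, and does not
change when $g_t$ is applied to $y$ at all sites of $A_i'$.

\begin{proposition}\label{prop:step}
For $u\ne v$ we have $|\Gamma_{uv}|\lesssim G_{uv}$. Moreover, let
$A\subset A'\subset\Lambda$, and let $h$ be equal to $1$ on $A'$ and to $0$ outside
$\Lambda$. If $|F|\le1$ depends on the spins in $A$ and $|t|\le\pi$, then
\[
|\av{F\circ g_t}_\Lambda-\av F_\Lambda|^2\lesssim
\sum_{u,v\in\Lambda}|\Gamma_{uv}|(h_u-h_v)^2+\sum_uh_u^2\,G(u,\Lambda^c)+G(A,A'^c).
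\]
\end{proposition}

\begin{proof}
In the two-replica version, swapping the replicas on the cluster of $u$ changes the
sign of $\Delta_u\Delta_v$ unless $u\lr v$. So~\eqref{eq:Gamma} and~\eqref{eq:Hess}
give
\begin{equation}\label{eq:Gconn}
\Gamma_{uv}=-\tfrac12\,\E[\Delta_u\Delta_v\one_{u\lr v}]\qquad(u\ne v).
\end{equation}
Summing Lemma~\ref{lem:perco}(a) over self-avoiding paths proves the first claim.

Next, take four replicas, and let $D$ be the set of edges leaving $\Lambda$. Then $p^D$
is rotation invariant, so $\sum_v\partial_u\partial_v\log p^D=0$. Therefore
\[
\sum_{v\in\Lambda}\Gamma_{uv}
=-\sum_{v\in\Lambda}\E\bigl[X_{uv}(\xi^1,\xi^2)-X_{uv}(\xi^3,\xi^4)\bigr].
\]
If $u\not\lr v$, the integrand changes sign when $(12)(34)$ is applied to the cluster
of $u$. If $u\lr v$ and $u$ is unmarked, it changes sign when $(13)(24)$ is applied to
that cluster. Lemma~\ref{lem:perco}(c) thus gives
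$|\sum_v\Gamma_{uv}|\lesssim G(u,\Lambda^c)$. Hence
\[
\sum_{u,v}\Gamma_{uv}h_uh_v
=-\frac12\sum_{u,v}\Gamma_{uv}(h_u-h_v)^2+\sum_uh_u^2\sum_v\Gamma_{uv}
\]
is bounded by a constant times the first two terms in the statement.

Finally, apply Lemma~\ref{lem:local} with $A_1=A$, $A_1'=A'$, $A_2'=\emptyset$ and
$U=F(g_{-\xi^1}y)$, so that $\E\,U=\av F_\Lambda$. Replacing $F$ by $F\circ g_t$
replaces $\tilde U$ by $\tilde U\circ g_{th}$. Therefore
\[
|\av{F\circ g_t}_\Lambda-\av F_\Lambda|
\le|\E\,\tilde U(g_{th}Y)-\E\,\tilde U(Y)|+C\min\{1,G(A,A'^c)\},
\]
and~\eqref{eq:Mermin} concludes the proof.
\end{proof}

\subsection{Long edges are screened}

We return to $J\in\cJ(\Phi,\epsilon)$. A path of $n$ steps that covers a distance
larger than $\rho$ has a step longer than $\rho/n$. So~\eqref{eq:tau} gives
\begin{equation}\label{eq:Gtail}
G(u,B(u,\rho)^c)\le\sum_nn^22^{-n}\tau(\rho/n)\lesssim\tau(\rho)\qquad(\rho\ge1).
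\end{equation}
We now show that the tail of $\Gamma$ is smaller than this, by the nonincreasing factor
\begin{equation}\label{eq:q}
q(\rho)=\min\Bigl\{1,\ \inf_{2\le r\le\rho^{1/4}}\bigl(r^{-1}+r^4m(r^4,\rho)\bigr)\Bigr\}.
\end{equation}

\begin{proposition}\label{prop:screen}
If $\rho\ge1$ and $B(u,\rho)\subset\Lambda$, then
$\sum_{v\in\Lambda:\,\|v-u\|>2\rho}|\Gamma_{uv}|\lesssim\tau(\rho)\,q(\rho)$.
\end{proposition}

\begin{proof}
The bound $C\tau(\rho)$ follows from Proposition~\ref{prop:step} and~\eqref{eq:Gtail}.
Fix $2\le r\le\rho^{1/4}$. For each $v$ in the sum, put
\[
A_1=B(u,r),\quad A_1'=B(u,r^4),\quad A_2=B(v,r)\cap\Lambda,\quad A_2'=B(v,r^4)\cap\Lambda .
\]
Then $A_1'\subset B(u,\rho)$ and $A_2'\cap B(u,\rho)=\emptyset$. Edges between $A_1$ and
$A_2$ are longer than $\rho$, so
\begin{equation}\label{eq:count}
|J|(A_1,A_2)\lesssim r^2\tau(\rho),\qquad\sum_v|J|(A_1,A_2)\lesssim r^4\tau(\rho).
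\end{equation}
We start from~\eqref{eq:Gconn}, in the two-replica version.

\emph{Reduction to a single long edge.} Let $\cN$ be the number of open edges
$\{u',v'\}$, with $u'\in A_1$ and $v'\in A_2$, such that $u$ is connected to $u'$ inside
$A_1$ and $v$ is connected to $v'$ inside $A_2$. Then
\[
|\one_{u\lr v}-\cN|\le\one_{u\lr v,\ \cN=0}+\cN(\cN-1).
\]
An open self-avoiding path of $n$ steps from $u$ to $v$ has a step longer than
$\rho/n$. If $\cN=0$, it also has another step longer than $r/n$. By
Lemma~\ref{lem:perco}(a), the first error term therefore contributes to
$\sum_v|\Gamma_{uv}|$ at most
\[
C\sum_nn^22^{-n}\tau(\rho/n)\,\tau(r/n)\lesssim\tau(\rho)\tau(r)\lesssim\tau(\rho)/r .
\]
The second is at most the number of ordered pairs of distinct open edges between $A_1$
and $A_2$. By~\eqref{eq:count} and~\eqref{eq:tau}, it contributes at most
\begin{equation}\label{eq:second}
C\sum_v|J|(A_1,A_2)^2\lesssim r^6\tau(\rho)^2\lesssim\tau(\rho)/r .
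\end{equation}

Let $\chi_{u'}$ and $\chi_{v'}$ be the conditional probabilities, given
$(Y,\xi^1,\xi^2)$, of the two connections in the definition of $\cN$. The edges are
conditionally independent, so
\[
\E[\Delta_u\Delta_v\,\cN]=\sum_{u'\in A_1,\,v'\in A_2}
\E\bigl[\Delta_u\chi_{u'}\,(1-e^{-\lambda_{u'v'}})\,\chi_{v'}\Delta_v\bigr].
\]
Replacing $1-e^{-\lambda}$ by $\lambda$ creates an error of at most $\lambda^2$, whose
total contribution is again bounded by~\eqref{eq:second}. It remains to estimate
$\E\,U$ for $U=\Delta_u\chi_{u'}\lambda_{u'v'}\chi_{v'}\Delta_v$. By
Lemma~\ref{lem:local} and~\eqref{eq:Gtail},
\begin{equation}\label{eq:locU}
|\E\,U-\E\,\tilde U(Y)|\lesssim|J_{u'v'}|\,r^2\tau(r^4/2)\lesssim|J_{u'v'}|\,r^{-5}.
\end{equation}
The function $\tilde U$ depends only on the sites of $A_1'\cup A_2'$, and
$|\tilde U|\lesssim|J_{u'v'}|$ by~\eqref{eq:moment}.

\emph{The cancellation.} Apply $g_t$ to $y$ at the sites of $A_1'$ only. This changes
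neither $\nu_y^D$ nor $\chi_{u'},\chi_{v'}$. It turns $\lambda_{u'v'}$ into the positive
part of
\[
J_{u'v'}\bigl[f(g_tS^1_{u'}\cdot S^1_{v'})+f(g_tS^2_{u'}\cdot S^2_{v'})
-f(g_tS^1_{u'}\cdot S^2_{v'})-f(g_tS^2_{u'}\cdot S^1_{v'})\bigr].
\]
Each of the four terms is a translate of $t\mapsto f(g_ty_{u'}\cdot y_{v'})$, so this
expression has zero mean over $t\in[0,2\pi]$. The mean of its positive part is thus
half the mean of its absolute value, and is symmetric in $\xi^1_{u'},\xi^2_{u'}$.

Now exchange $\xi^1$ and $\xi^2$ on all of $A_1'$. This preserves that mean, as well as
$\nu_y^D\otimes\nu_y^D$, $\chi_{u'}$, $\chi_{v'}$ and $\Delta_v$, but it changes the
sign of $\Delta_u$. Hence $\tilde U$ has zero mean over $t$.

Recall that $Y=g_\xi S$, with $\xi$ independent of $S$. For fixed $\xi$, the function
$S\mapsto\tilde U(g_\xi S)$ is therefore balanced in the spins of $A_1'$. Conditioning
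on the spins outside $B(u,\rho)$ gives
$|\E\,\tilde U(Y)|\lesssim|J_{u'v'}|\,m(r^4,\rho)$. We add~\eqref{eq:locU} and sum over
$u'$, $v'$ and $v$ using~\eqref{eq:count}. The result is at most
$C\tau(\rho)\bigl(r^{-1}+r^4m(r^4,\rho)\bigr)$.
\end{proof}

From now on, $K$ and $Z$ are defined with the function~\eqref{eq:q}. Let
$1\le r_0\le r_1<r_2\le r_3/2$ and $\Lambda=B_{r_3}$. By
Proposition~\ref{prop:screen}, Lemma~\ref{lem:wave} applies with the radii $r_1,r_2$
and $\gamma_{uv}=c|\Gamma_{uv}|$ for distinct $u,v\in\Lambda$ (and $\gamma_{uv}=0$
otherwise). Proposition~\ref{prop:step} then shows that every balanced $F$ with
$|F|\le1$, depending on the spins in $B_{r_0}$, satisfies
\begin{equation}\label{eq:annulus}
\bigl|\av F^{J,\bar S}_{B_{r_3}}\bigr|^2\lesssim\frac1{Z(r_1,r_2)}+\frac1{r_1}
+G(B_{r_0},B_{r_1}^c)+G(B_{r_2},B_{r_3}^c).
\end{equation}

\subsection{The stiffness stays bounded}

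\begin{proposition}\label{prop:bounded}
If $\epsilon=0$, then $K(\infty)<\infty$, and $m(R)$ decays faster than any power of
$\log R$.
\end{proposition}

\begin{proof}
Use~\eqref{eq:annulus} with the radii $R_n,R_{n+1},R_{n'-1},R_{n'}$.
By~\eqref{eq:Gtail} and~\eqref{eq:tau}, its last two terms are at most $C/R_n$.
So~\eqref{eq:blockhyp} holds for some $b'$. Fix $z\ge16Q^3$, and apply
Lemma~\ref{lem:blocks} with $2\delta=z^{-10}$. In this proof, constants may depend on
$z$.

For large $l$, the number $r=z^l$ satisfies $r^4\le R_{n_i}$, where
$i=\lfloor l/2\rfloor$. Then
\[
q(R_{n_l})\le z^{-l}+z^{4l}(2\delta)^{l/2}=2z^{-l}.
\]
Hence $q(R_n)\lesssim z^{-l(n)}$ for all $n$. Put
\[
a_n=\Phi(R_n)\,z^{-l(n)},\qquad\bar a_n=\max_{i\le n}\,(2/3)^{n-i}a_i .
\]
We have $a_{n+1}\le Qa_n$ and
$\bar a_{n+1}=\max(a_{n+1},\frac23\bar a_n)\le Q\bar a_n$. By~\eqref{eq:Ksum},
\begin{equation}\label{eq:ka}
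k_n\lesssim\sum_{i\le n}2^{i-n}a_i\lesssim\bar a_n .
\end{equation}

\emph{The sequence $\bar a_n$ takes arbitrarily small values.} Suppose that
$\inf_n\bar a_n>0$, and let $I=\{n:\bar a_n=a_n\}$. At an index outside $I$ the
sequence is multiplied by $\frac23$, and at an index in $I$ by at most $Q$. So $I$ has
positive lower density. Since $1/\Phi(R_n)$ is nonincreasing and not summable,
\[
\infty=\sum_{n\in I}\frac1{\Phi(R_n)}\le\sum_n\frac{z^{-l(n)}}{\bar a_n}.
\]
However, the sum of $1/\bar a_n$ over one block is bounded uniformly in the block.
Indeed, its last three terms are bounded by assumption. The others sum to at most $CM$,
by~\eqref{eq:ka} and the minimality of $n_{l+1}$. The right-hand side is therefore
finite, a contradiction.

\emph{Once small, it stays small.} By~\eqref{eq:ka}, there is $\kappa>0$ such that
$\bar a_i\le\kappa$ implies $1/k_i\ge M$. If $\bar a_i\le\kappa$ and $i\ge n_0$, then
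$l(i+3)>l(i)$, and so
\[
a_{i+3}\le Q^3z^{-1}a_i\le a_i/16 .
\]
Choose $n\ge n_0$ with $\bar a_n\le\kappa/Q^2$. Then $\bar a_i\le\kappa$ for
$i=n,n+1,n+2$, and by induction for all $i\ge n$. Consequently $\sum_i2^ia_i<\infty$,
which gives $K(\infty)<\infty$. Moreover $l(i)\ge i/3-C$, so
$m(R_i)\le(2\delta)^{l(i)}\lesssim z^{-i}$. Since $\log R_i=2^i$ and $z$ is arbitrarily
large, the second claim follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}

Put $\theta(R)=R^2\tau(R)(\log R)^4\,\omega(R)$. We claim that, for $L\ge8$, $i\ge1$
and all $R$ larger than some $R(L)$,
\begin{equation}\label{eq:onescale}
m(R/L,R)\lesssim\Bigl(\frac{K(R)}{\log L}\Bigr)^{1/2}+\theta(R),\qquad
d(B_R,B_{L^iR})\lesssim L^{-i}\,\theta(R),
\end{equation}
with constants independent of $L$. The second bound follows from
Lemma~\ref{lem:delete}(ii) with $\rho=L^iR/2$, and~\eqref{eq:tau}.

For the first, delete all edges longer than $R/(\log R)^2$. By
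Lemma~\ref{lem:delete}(ii), this costs at most $C\theta(R)$. Then
apply~\eqref{eq:annulus} to the new couplings, with the radii $R/L$, $2R/L$, $R/2$ and
$R$. We have $Z(2R/L,R/2)\ge\log(L/4)/K(R)$. A path now needs at least $(\log R)^2/L$
steps to cover the distance $R/L$. So the other three terms add up to at most
\[
\frac LR+CR^2\sum_{n\ge(\log R)^2/L}n2^{-n},
\]
which is less than $1/\log L$ for large $R$. This proves~\eqref{eq:onescale}.

Let $K_1=K^\circ(\infty)+2$, which is finite by Proposition~\ref{prop:bounded}. Fix $L$
large and $\theta_0>0$ small, so that for $R\ge R(L)$ the condition
\begin{equation}\label{eq:good}
K(R)\le K_1\quad\text{and}\quad\theta(R)\le\theta_0
\end{equation}
implies $m(R/L,R)\le4^{-2}$ and $d(B_R,B_{L^iR})\le4^{-3i}$. By
Proposition~\ref{prop:bounded}, there is $r_*\ge\max(2,R(L))$ such that
$\theta^\circ\le\theta_0/2$ on $[r_*,\infty)$. Put $\eta=\log2/\log L$. None of these
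choices depends on $\epsilon$.

Suppose that~\eqref{eq:good} holds on $[r_*,R]$. Lemma~\ref{lem:chain}, applied to the
boxes of radii $L^k\max(r,r_*)$, gives
\begin{equation}\label{eq:final}
m(r,\rho)\le2r_*^\eta\,(r/\rho)^\eta\qquad(1\le r\le\rho\le R).
\end{equation}
Taking $r=\rho^{\eta/9}$ in~\eqref{eq:q} when this is at least $2$, we get
$q(\rho)\lesssim\rho^{-\eta/9}$ for $1\le\rho\le R$. Since $q(\rho)\le q(\sqrt\rho)$, it
follows that
\[
q(\rho)\lesssim\rho^{-\eta/18},\qquad\omega(\rho)\lesssim\rho^{-\eta/4}
\qquad(1\le\rho\le R^2).
\]
Assume that $\epsilon\le\eta/36$. There is then $R_*\ge r_*$, independent of $\epsilon$
and $R$, such that for $R\ge R_*$ these two bounds imply $K(R^2)\le K(R_*)+1$ and
$\theta\le\theta_0$ on $[R_*,R^2]$.

Finally, by~\eqref{eq:trunc}, we can take $\epsilon>0$ so small that
$K(R_*)\le K^\circ(\infty)+1$ and $\theta\le\theta_0$ on $[r_*,R_*]$.
Then~\eqref{eq:good} holds on $[r_*,R_*]$, and it extends from $[r_*,R]$ to $[r_*,R^2]$
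for every $R\ge R_*$. So~\eqref{eq:final} holds for all $R$, and the theorem follows
from~\eqref{eq:DLR}.\qed

\section{Proof of Theorem~\ref{thm:resist}}

We now define $m$ and $d$ with the class $\{J:|J_{uv}|\le\bar J_{u-v}\}$, and let
constants depend on $\bar J$. Lemma~\ref{lem:delete}(i), Lemma~\ref{lem:chain} and
Proposition~\ref{prop:step} remain valid. Put
$\cE(h)=\frac12\sum_{u,v}\bar J_{u-v}(h_u-h_v)^2$. The Cauchy--Schwarz inequality along
the steps of a path gives $\sum_{u,v}\bar J^{*n}_{u-v}(h_u-h_v)^2\le2n^2\cE(h)$. Hence
$\sum_{u,v}G_{uv}(h_u-h_v)^2\lesssim\cE(h)$.

Let $h:\Z^2\to[0,1]$ be equal to $1$ on $A$ and to $0$ outside $\Lambda$. We apply
Proposition~\ref{prop:step} with $A'=\{h\ge\frac12\}$ and the function $\min(1,2h)$.
Each of its three terms is at most $C\sum G_{uv}(h_u-h_v)^2$, so
\begin{equation}\label{eq:cap}
m(A,\Lambda)^2\lesssim\cE(h).
\end{equation}
If $\bar J$ is recurrent, the infimum of $\cE(h)$ over such $h$ tends to $0$ as
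$\Lambda\uparrow\Z^2$. Every bounded balanced local function then has zero mean under
every Gibbs measure. Applied to $F-F\circ g$, this proves the $SO(N)$-invariance.

For the decay estimate, we chain the level sets of the resolvent
\[
h_u=\int_{[-\pi,\pi]^2}\frac{e^{\mathrm ik\cdot u}}{\psi(k)+\kappa}\,\frac{\dd k}{(2\pi)^2},
\]
where $\kappa>0$ is so small that $h_0-h_x\ge\cR(0,x)/4$. The function $h$ is positive
and summable, and $\sum_v\bar J_{u-v}(h_u-h_v)=\one_{u=0}-\kappa h_u$. Summing this
identity over the finite set $\{h>t\}$ gives
\begin{equation}\label{eq:flux}
\sum_{u,v:\ h_u>t\ge h_v}\bar J_{u-v}(h_u-h_v)\le1\qquad(t>0).
\end{equation}
Let $L$ be a large constant and $n=\lfloor(h_0-h_x)/L\rfloor-1$. We may assume that
$n\ge1$. Put $t_k=h_0-(k+1)L$ and $A_k=\{h>t_k\}$ for $0\le k\le n$. Then $0\in A_0$ and
$x\notin A_n$.

The function $\tilde h=\min\{1,(h-t_{k+1})_+/L\}$ equals $1$ on $A_k$ and $0$ outside
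$A_{k+1}$. When $h_u>h_v$,
\[
(\tilde h_u-\tilde h_v)^2\le\frac{h_u-h_v}{L^2}\int_{t_{k+1}}^{t_k}\one_{h_u>t\ge h_v}\,\dd t .
\]
So $\cE(\tilde h)\le1/L$ by~\eqref{eq:flux}, and $m(A_k,A_{k+1})^2\lesssim1/L$
by~\eqref{eq:cap}.

Next let $t=(t_k+t_{k+i})/2$, and for $y\in\Z^2$ put
\begin{equation}\label{eq:zeta}
\zeta^y_u=\min\{(h_u-t)_+,\,(t-h_{u+y})_+\}.
\end{equation}
By~\eqref{eq:flux}, $\sum_y\bar J_y\sum_u\zeta^y_u\le1$. If $u\in A_k$ and
$u+y\notin A_{k+i}$, then $\zeta^y_u\ge iL/2$. Lemma~\ref{lem:delete}(i) and
Lemma~\ref{lem:JN} of Appendix~\ref{app:tech} therefore give
\[
d(A_k,A_{k+i})\le2b\sum_y\bar J_y\,\#\{u:\zeta_u^y\ge iL/2\}\lesssim e^{-ciL}.
\]
For large $L$, Lemma~\ref{lem:chain} applies with $\delta=\frac14$. It gives
$m(A_0,A_n)\le2^{-n}\le4\cdot2^{-\cR(0,x)/(4L)}$, and we conclude
by~\eqref{eq:DLR}.\qed

\section{Proof of Corollary~\ref{cor:XY} and Theorem~\ref{thm:slow}}

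We use four classical facts about the $XY$ model with nonnegative couplings.
\begin{itemize}
\item[(F1)] On a finite graph, $\av{S_u\cdot S_v}$ is nondecreasing in each
coupling~\cite{Ginibre}.
\item[(F2)] Let $\kappa>0$. At low enough temperature, the nearest-neighbor model on
$\Z^2$ with free boundary condition satisfies
$\av{S_0\cdot S_x}\ge c\|x\|^{-\kappa}$ for $x\neq0$~\cite{FS}.
\item[(F3)] Let $J$ be a nonnegative combination of the nearest-neighbor kernel and of
$\|x\|_1^{-\alpha}$, $\alpha>2$, and let $\psi(k)=\sum_xJ_x(1-\cos k\cdot x)$. Every
periodic state satisfies the infrared bound~\cite{FILS,Biskup}
\[
\av{S_0\cdot S_x}=M_*+\int e^{\mathrm ik\cdot x}\,\hat C(k)\,\frac{\dd k}{(2\pi)^2},
\qquad M_*\ge0,\quad0\le\hat C(k)\le\frac2{\beta\psi(k)} .
\]
Here $\hat C$ is integrable, so $\av{S_0\cdot S_x}\to M_*$ as $x\to\infty$.
\item[(F4)] Translation-invariant Gibbs measures are tangent to the pressure, which is
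convex in $J$~\cite[Chapter~16]{Georgii}. Hence, if $J'$ is obtained from $J''$ by
strictly increasing the entries at $\pm x$, then
$\av{S_0\cdot S_x}_{\mu'}\ge\av{S_0\cdot S_x}_{\mu''}$ for any such measures
$\mu',\mu''$ associated with $J',J''$.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:XY}]
Put $\epsilon=4-\alpha$. Then $J\in\cJ(\Phi,\epsilon)$ for an absolute constant $\Phi$.
Part (i) follows from Theorem~\ref{thm:smooth}, (F1) and (F2).

For $|k|=e^{-t}\le1$, the terms of $\psi$ with $\|x\|_1\le e^t$ give
\[
\psi(k)\ge c|k|^2\sum_{1\le n\le e^t}n^{\epsilon-1}\ge c'|k|^2(1+t+\epsilon t^2),
\]
and $\psi(k)\ge c$ for $|k|\ge1$. So $\int\dd k/\psi\le C\ell$. Then (F3) at $x=0$ gives
$M_*\ge1-C\ell/\beta$, which proves (ii). For $\alpha=4$, the same bounds give
\[
1-\av{S_0\cdot S_x}\le\frac C\beta\int\frac{1-\cos k\cdot x}{\psi(k)}\,\dd k
\le\frac{C'}\beta\log(2+\log\|x\|),
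\]
which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Let $\bar J_x\propto\|x\|_1^{-\alpha}$ have total mass $1$, and let $J^0$ be its
nearest-neighbor part. Take $\beta$ so large that (F2) holds for $J^0$ with
$\kappa=(4-\alpha)/2$. The set $\mathcal X$ of symmetric $J$ with $J^0\le J\le\bar J$ is
compact in $\ell^1$. We show that a generic element of $\mathcal X$, in the sense of
Baire, has the required properties.

Recurrence means that the infimum of $\sum_{u,v}J_{u-v}(h_u-h_v)^2$, over finitely
supported $h$ with $h_0=1$, is zero. This is a $G_\delta$ condition on $J$. It holds
for all finite-range $J$, and these are dense in $\mathcal X$.

Let $c_x(J)$ be the minimum of $\av{S_0\cdot S_x}_\mu$ over translation-invariant Gibbs
measures. It is lower semicontinuous in $J$, because weak limits of Gibbs measures along
an $\ell^1$-convergent sequence of couplings are Gibbs for the limit. So the sets
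\[
\mathcal U_n=\{J\in\mathcal X:\ c_x(J)>a(x)\text{ for some }x\text{ with }\|x\|\ge n\}
\]
are open. It remains to prove that they are dense.

For $0<\delta<\frac12$, let $\mu^\delta$ be a periodic state for
$J^\delta=(1-\delta)J^0+\delta\bar J$. These couplings satisfy
$\psi(k)\ge c\delta|k|^{\alpha-2}$. We use (F1) and (F2) for a lower bound, and (F3) for
an upper bound, to get
\[
cR^{-\kappa}\le|B_R|^{-2}\sum_{u,v\in B_R}\av{S_u\cdot S_v}_{\mu^\delta}
\le M_*+C_\delta R^{\alpha-4}.
\]
(For the upper bound, split the integral at $|k|=1/R$ and apply Parseval's identity to
the outer part.) As $\kappa<4-\alpha$, this forces $M_*>0$.

Given $J\in\mathcal X$, put $J'=(1-2\delta)J+2\delta\bar J$. Then $J'\ge J^\delta$, with
strict inequality when $\|x\|_1>1$. Fix such an $x$, and let $J''$ be $J'$ with its
entries at $\pm x$ lowered to $J_x^\delta$. Let $\mu''$ be a periodic state for $J''$,
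taken along a subsequence of the tori defining $\mu^\delta$. By (F4) and (F1),
\[
c_x(J')\ge\av{S_0\cdot S_x}_{\mu''}\ge\av{S_0\cdot S_x}_{\mu^\delta}.
\]
The right-hand side tends to $M_*>0$ as $x\to\infty$, so $J'\in\mathcal U_n$ for every
$n$. Finally, $J'\to J$ as $\delta\to0$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Percolation estimates}\label{app:perco}

\begin{proof}[Proof of Lemma~\ref{lem:perco}]
We treat four replicas; for two, omit the replicas $3$ and $4$. Let
\[
\varpi(\sigma)=\sup_{|S-S'|\le2\sigma}\int|f(S\cdot y)-f(S'\cdot y)|\,\dd y ,
\]
where $S,S',y\in\mathbb S^{N-1}$. For uniform $y$, the law of $S\cdot y$ does not depend
on $S$. Approximating $f$ by continuous functions in $L^1$ of this law shows that
$\varpi(\sigma)\to0$ as $\sigma\to0$. We choose $\sigma$ such that
$32e^{14b}\varpi(\sigma)\le\frac12$.

(a) With respect to $\dd y\prod_{u,i}\varphi(\xi_u^i)\,\dd\xi^i_u$, the joint density of
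$Y$ and the replicas is
\[
\frac{p_0(S^1)\,p_0(S^2)\,p_0^D(S^3)\,p_0^D(S^4)}{p(y)\,p^D(y)^2}.
\]
Changing one coordinate $y_v$ changes each of these seven factors by a factor at most
$e^{2b}$. So the conditional density of $Y_v$, given the replicas and the other
coordinates of $Y$, is at most $e^{14b}$.

For an edge $e=\{u,v\}\notin D$ inside $\Lambda$, we have
\[
\lambda_e\le2|J_e|\sum_{i,j}\bigl|f(S_u^i\cdot S_v^j)-f(Y_u\cdot Y_v)\bigr|,\qquad
S_u^i\cdot S_v^j=(g_{\xi^j_v-\xi^i_u}Y_u)\cdot Y_v .
\]
Integrating out $Y_v$ alone thus bounds the conditional expectation of $\lambda_e$ by
$32e^{14b}\varpi(\sigma)|J_e|\le\frac12|J_e|$. The probability in (a) is at most the
$\P_\xi$-expectation of $\prod_{e\in T\cup T'}\lambda_e$. Bound the factors in $T'$ by
$8b|J_e|$. Then remove the leaves of $T$ one at a time, integrating out $Y_v$ at the
leaf $v$. At each stage only one of the remaining factors depends on $Y_v$.

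(b) If $u$ is marked, take a shortest open path from $u$ to an endpoint of an open edge
$e\in D$. This path uses no edge of $D$, so it stays in $A'$, and $e$ leaves $A'$. Let
$n$ be its number of vertices. By (a), the probability is at most
$\sum_n2^{1-n}\,8b\,|J|^n(u,A'^c)\le16b\,G(u,A'^c)$.

(c) Take the path from (b), with $A'=\Lambda$, and join $v$ to it by a shortest open
path, possibly empty. The union of the two paths is a tree with no edge in $D$. We apply
(a), and sum over the $n$ possible junction points and over the second path, including
its endpoint $v$. This multiplies the $n$th term in (b) by at most
$n\sum_{j\ge0}2^{-j}=2n$. The total is at most $32b\,G(u,\Lambda^c)$.
\end{proof}

\subsection{Technical estimates}\label{app:tech}

\begin{proof}[Proof of Lemma~\ref{lem:delete}]
Write $f_e=f(S_u\cdot S_v)$ for $e=\{u,v\}$, and let $W=\sum_{e\in D}J_ef_e$. The
segment from $J'$ to $J$ lies in $\cJ$. Along it, the derivative of $\av F$ is
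$\av{(F-\av F)W}$, which is bounded by $2\av{|W|}$. This proves (i).

For (ii), assign to each $e\in D$ one of its endpoints $u(e)\in\Lambda$. The edges
assigned to a given site have total weight at most $\tau(\rho)$. Fix $e'\in D$. At most
$CR^{3/2}$ sites of $\Lambda$ lie within distance $\sqrt R$ of $\Lambda^c$ or of an
endpoint of $e'$. If $u(e)$ is not one of them, we condition on the spins outside
$B(u(e),\sqrt R)$. Since $f_e$ is balanced in $S_{u(e)}$, this gives
$|\av{f_ef_{e'}}|\le b^2m(\sqrt R)$. Hence
$\av{W^2}\lesssim b^2R^4\tau(\rho)^2\bigl(m(\sqrt R)+R^{-1/2}\bigr)$, and (ii) follows
from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wave}]
Write $Z=Z(r,R)$. For $u\in B_R$ put $t_u=\max(\|u\|,r)$, $t_u^*=t_u^2\wedge R$ and
$h_u=Z(t_u,R)/Z$. Let $h=0$ outside $B_R$. By symmetry, it suffices to sum over pairs
with $u\in B_R$ and $\|v\|\ge\|u\|$. The integrand of $Z$ is decreasing, so for such
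pairs
\[
|h_u-h_v|\le\min\Bigl\{1,\ \frac{\|u-v\|\wedge R}{Z\,t_u\,K(t_u^*)}\Bigr\}.
\]
The assumptions on $\gamma$ give
\[
\sum_v\gamma_{uv}\bigl(\|u-v\|\wedge2t_u^*\bigr)^2
=8\int_0^{t_u^*}\rho\sum_{v:\,\|v-u\|>2\rho}\gamma_{uv}\,\dd\rho\le8K(t_u^*).
\]
If $t_u^2<R$, we use the bound $|h_u-h_v|\le1$ for $\|v-u\|>2t_u^2$. In all cases, the
contribution of $u$ is at most
\[
\frac8{Z^2\,t_u^2\,K(t_u^*)}+\tau(t_u^2).
\]
There are $8n$ sites of norm $n\ge1$. The first terms thus sum to at most
$C(1+Z)/Z^2\le2C/Z$. By~\eqref{eq:tau}, the second terms sum to at most $C/r$.
\end{proof}

\begin{lemma}\label{lem:JN}
There are $c,C>0$, depending only on $\bar J$, such that the
functions~\eqref{eq:zeta} satisfy
$\#\{u:\zeta^y_u\ge a\}\le Ce^{-ca}\sum_u\zeta_u^y$ for all $a\ge8$.
\end{lemma}

\begin{proof}
Let $\|\zeta\|_*=\sup_\Box|\Box|^{-2}\sum_{u,v\in\Box}|\zeta_u-\zeta_v|$, where $\Box$
runs over lattice squares. The John--Nirenberg inequality~\cite{JN}, in its dyadic
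form, states the following. In a dyadic square, the proportion of sites at which
$\zeta$ differs from its average by at least $a$ is at most $Ce^{-ca/\|\zeta\|_*}$, with
absolute constants.

Since the support of $\bar J$ generates $\Z^2$, we have $\psi(k)\ge c|k|^2$ on
$[-\pi,\pi]^2$~\cite[Section~7]{Spitzer}. Given a square of side $n$, split the integral
defining $h$ at $|k|=1/n$. The inner part oscillates on the square by at most
$C\int_{|k|\le1/n}n|k|^{-1}\,\dd k\le C'$. The outer part has squared $\ell^2$-norm at
most $C\int_{|k|>1/n}|k|^{-4}\,\dd k\le C'n^2$, so its mean absolute value on the square
is bounded. Hence $\|h\|_*\le C$, uniformly in $\kappa$. It follows that
$\|\zeta^y\|_*\le2\|h\|_*\le2C$.

Consider the maximal dyadic squares on which the average of $\zeta^y$ exceeds $1$. They
are disjoint, they cover $\{\zeta^y>1\}$, and their total size is at most
$\sum_u\zeta_u^y$. By maximality, the average on each of them is at most $4$. Applying
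the John--Nirenberg inequality in each square, at level $a/2$, proves the claim.
\end{proof}

\end{document}
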